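\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{prob}[thm]{Problem}
\numberwithin{equation}{section}

\def\Pb{\mathbf P}
\def\Eb{\mathbb E}
\def\rr{\mathbb R}
\def\zz{\mathbb Z}
\def\cO{\mathcal O}
\def\cA{\mathcal A}
\def\de{\delta}
\def\ep{\varepsilon}
\def\poly{\mathrm{poly}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\im}{Im}

\title{Sorting Probability for Posets of Large Width}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $L$ be a uniform random linear extension of a finite poset $P$. The
\emph{sorting probability} $\de(P)$ is the least value of
$\bigl|\Pb[L(x)<L(y)]-\Pb[L(y)<L(x)]\bigr|$ over distinct elements $x,y$.
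Kahn and Saks conjectured, and Aires recently proved, that $\de(P)\to0$ as the
width $w$ of $P$ grows. We show that the worst-case rate of convergence is
$(\log w)^{-\Theta(1)}$. In particular, there is no polynomial rate, even for
posets in which almost all elements form an antichain.
\end{abstract}

\maketitle

\section{Introduction}

A poset with a large antichain has many incomparable pairs, and one expects some
pair to be ordered almost like a fair coin in a random linear extension. This is
the \emph{Kahn--Saks conjecture} of 1984, which became a theorem in 2026. The
theorem leaves open how fair the coin is. For Young diagrams with a bounded
number of long rows, Chan, Pak and Panova bounded the bias by a negative power of
the size, and they conjectured such a bound for every diagram that is not a
chain. Simple examples of large width also have polynomially small bias.

In this paper we show that general posets behave very differently. The width
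needed to force a pair of bias at most $\ep$ is \emph{exponential} in a power
of $1/\ep$. The main contribution is a construction of posets for which so large
a width is necessary. We also prove that it is sufficient, by an argument which
gives a short proof of the Kahn--Saks conjecture.

\subsection{Sorting probability}
Let $P=(X,\prec)$ be a poset with $n$ elements. Its \emph{linear extensions} are
the bijections $L:X\to\{1,\dots,n\}$ with $L(x)<L(y)$ whenever $x\prec y$, and
their number is $e(P)$. Following~\cite{CPP1}, for uniform random $L$ put
$$
\de(P;x,y):=\bigl|\Pb[L(x)<L(y)]-\Pb[L(y)<L(x)]\bigr|,
\qquad \de(P):=\min_{x\ne y}\de(P;x,y).
$$
(In~\cite{Air,AK1} the symbol $\de(P)$ stands for our $\frac12(1-\de(P))$.)
The \emph{width} of $P$ is the largest size of an antichain. Define
$$
\eta(w):=\sup\{\de(P)\,:\,P\text{ is a finite poset of width at least }w\}.
$$

\begin{thm}[Aires~\cite{Air}; conjectured by Kahn and Saks~\cite{KS}]\label{t:Aires}
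We have $\eta(w)\to0$ as $w\to\infty$.
\end{thm}

\subsection{Main results}
Recall that the \emph{dimension} of a poset is the least number of linear
orders whose intersection is the poset. Young diagrams have dimension at most two.

\begin{thm}\label{t:lower}
There are an absolute constant $C$ and a sequence of posets $P$, with
$n\to\infty$ elements, width $(1-o(1))\,n$ and dimension at most four, such that
$$
\de(P)\ \ge\ \frac1{(\log n)^{C}}\,.
$$
\end{thm}

Apart from the value of $C$, this cannot be improved.

\begin{thm}\label{t:upper}
There is an absolute constant $C$ such that every finite poset $P$ of width at
least $w\ge3$ satisfies
$$
\de(P)\ \le\ C\,\frac{\log\log w}{\sqrt{\log w}}\,.
$$
\end{thm}

Together, the two proofs determine the rate in the Kahn--Saks conjecture up to
the exponent of the logarithm.

\begin{thm}[Main theorem]\label{t:main}
There is an absolute constant $C$ such that, as $w\to\infty$,
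$$
(\log w)^{-C}\ \le\ \eta(w)\ \le\ (\log w)^{-\frac12+o(1)}.
$$
Consequently, the least width which forces $\de(P)\le\ep$ is
$\exp\bigl(\ep^{-\Theta(1)}\bigr)$ as $\ep\to0$.
\end{thm}

\subsection{Prior work on sorting probability}
The $\frac13$--$\frac23$ conjecture of Kislitsyn~\cite{Kis} and
Fredman~\cite{Fre} asserts that $\de(P)\le\frac13$ unless $P$ is a chain.
Linial~\cite{Lin} proved it for width two. The general bound $\frac5{11}$ of Kahn
and Saks~\cite{KS} was lowered to $1/\sqrt5$ by Brightwell, Felsner and
Trotter~\cite{BFT}, and recently by a further small constant by Aires, Chan, Pak
and Panova~\cite{ACPP}.

Koml\'os~\cite{Kom} proved that $\de(P)\to0$ when a positive fraction of the
elements are minimal. His tool was a selection theorem: under mild hypotheses, a
large family of random variables contains two whose order is almost unbiased.
Aires and Kahn~\cite{AK1} obtained $\de(P)\to0$ for posets of linear width, and
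for posets with $\omega(\log n)$ minimal elements. In~\cite{AK2} they obtained it
for bounded width and growing \emph{range}, the largest number of elements
incomparable with a single element. Aires's proof of Theorem~\ref{t:Aires} uses,
among other tools, Koml\'os selection, Shepp's XYZ inequality, and an inequality
of Haqi~\cite{Haq} for order ideals. These limit theorems are stated without rates.

Rates are known for particular families. Chan, Pak and Panova~\cite{CPP1} proved
$\de(P_\lambda)=O(n^{-1/2})$ for Young diagrams $\lambda$ with a fixed number of
rows, each of linear length, and for a large class of skew diagrams. For the
Catalan poset they proved $O(n^{-5/4})$, see~\cite{CPP2}. We know of no earlier
lower bound on $\eta(w)$ that decays more slowly than every power of $w$.

\subsection{Some examples}
Any two elements exchanged by an automorphism give $\de(P)=0$, and simple ways of
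breaking the symmetry gain little. In the disjoint union of chains of lengths
$1,2,\dots,w$, the minimal elements of the two longest chains have sorting
probability $1/(2w-1)$. Taking chains of very different lengths separates the
minimal elements. But then an element of a short chain can be compared with the
consecutive elements of a long one, and one of these comparisons is nearly fair.

A poset as in Theorem~\ref{t:lower} has to avoid both phenomena. Moreover, every
element which is added in order to separate the other elements must itself be
separated from all of them.

\subsection{This work in context}
For independent random variables $Y,Y'$, the bias $\Eb\sgn(Y-Y')$ is an
antisymmetric bilinear form in their laws. Near a fixed law, it is the sum of a
part that is linear in the two perturbations and a part that is bilinear in them.
The linear part can keep only $O(1/\ep)$ laws at pairwise bias $\ep$. The bilinear
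part can keep exponentially many, because the ``greater than'' relation on $2^d$
objects can be represented by inner products with margin $d^{-O(1)}$. This fact is
well known in communication complexity; see e.g.~\cite{SY}.

We realize such a representation inside a poset. The poset consists of
exponentially many small \emph{diamonds}, each carrying a code word, and two long
chains. The code word is written twice, once against each chain, so that the law
of every element of the diamond is affected by a complete copy of it. The chains
are pressed against the two ends of the linear extension, where they form no
balanced pairs.

The proof of Theorem~\ref{t:upper} shares two ingredients with earlier work. As
in~\cite{AK1}, a large antichain yields an element with much room to move. As
in~\cite{Air}, the absence of balanced pairs bounds packing numbers in a natural
metric on $P$. We make the packing bound quantitative, and apply it to the single
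cut of $P$ at the median of that element, in the spirit of Linial's
argument~\cite{Lin}. Neither the XYZ inequality nor Haqi's inequality is needed.

\subsection{Structure of the paper}
Section~\ref{s:def} collects notation and cited results.
Section~\ref{s:warmup} solves a version of the problem for vectors.
In Section~\ref{s:outline} we define the diamonds and state the Main
Lemma~\ref{l:main}, which is proved in Sections~\ref{s:marks}
and~\ref{s:diamonds}. Theorem~\ref{t:lower} is proved in Section~\ref{s:lower},
and Theorems~\ref{t:upper} and~\ref{t:main} in Section~\ref{s:upper}.
Sections~\ref{s:conj} and~\ref{s:final} contain open problems and remarks.

\section{Definitions, notation and background results}\label{s:def}

\subsection{Standard conventions}
We write $[n]=\{1,\dots,n\}$ and $t_+=\max\{t,0\}$. Logarithms are natural.
An \emph{ideal} of a poset is a downward closed subset, and a \emph{filter} is an
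upward closed subset. The disjoint union of posets is $P+Q$. The linear sum, in
which $P$ lies below $Q$, is $P\oplus Q$.

In Sections~\ref{s:outline}--\ref{s:lower}, the integer $d$ is sufficiently
large. Each occurrence of $\poly$ stands for a positive quantity that is at most
$d^{\,C}$, for an absolute constant $C$. The notation $O(1)$ also refers to an
absolute constant.

\subsection{Order polytopes}
The \emph{order polytope} $\cO(P)$ consists of the order preserving maps
$T:X\to[0,1]$. Its volume is $e(P)/n!$, see~\cite{Sta}. A uniform point of
$\cO(P)$ is obtained by sorting $n$ independent uniform numbers and assigning
them to the elements according to a uniform linear extension. Hence
$$
\de(P;p,q)=\bigl|\Eb\sgn(T(p)-T(q))\bigr|.
$$
It also follows that the densities of the $n$ coordinates add up to $n$.

\begin{thm}[Edelman, Hibi and Stanley~\cite{EHS}]\label{t:EHS}
For every antichain $A$ of a finite poset $P$, we have
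$\sum_{x\in A}e(P-x)\le e(P)$.
\end{thm}

\subsection{Log-concavity}
We use Pr\'ekopa's theorem~\cite{Pre}, that marginals of log-concave functions
are log-concave. If a real random variable $Z$ has a log-concave density, then for
all $t>0$,
\begin{equation}\label{eq:lc}
\Pb\bigl[|Z|\le t\bigr]\le\frac{3t}{\Eb|Z|}
\qquad\text{and}\qquad
\Pb\bigl[|Z|>t\bigr]\le2\exp\Bigl(-\frac{t}{9\,\Eb|Z|}\Bigr).
\end{equation}
The first inequality is standard; with this constant it is \cite[Lemma~4.4]{AK1}.
The second is Borell's lemma~\cite{Bor} applied to the interval
$[-3\Eb|Z|,3\Eb|Z|]$.

\subsection{Small values of polynomials}
The next statement is a special case of \cite[Theorem~8]{CW}, combined with the
equivalence of norms on a finite-dimensional space.

\begin{thm}[Carbery and Wright]\label{t:CW}
There is an absolute constant $C_0$ with the following property. Let $F$ be a
real polynomial in two variables, of degree at most six, which has a coefficient
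of absolute value at least one. Then for every $\theta>0$, the subset of $[1,2]^2$
on which $|F|\le\theta$ has area at most $C_0\,\theta^{1/6}$.
\end{thm}

\section{Warmup}\label{s:warmup}

Both halves of Theorem~\ref{t:main} have a simple analogue in linear algebra,
where the bias is replaced by the antisymmetric form $\im\langle v,v'\rangle$.
The two lemmas of this section will be used later.

\subsection{An upper bound}
The following proof uses entropy to pass to a measure with small covariance,
much as in~\cite{Eld}.

\begin{lemma}\label{l:hilbert}
Let $v_1,\dots,v_k$ be unit vectors in a complex Hilbert space, such that
$|\im\langle v_i,v_j\rangle|\ge\gamma>0$ for all $i\ne j$.
Then $\log k\le8/\gamma^2$.
\end{lemma}

\begin{proof}
We may assume $k\ge16$, since $\gamma\le1$ when $k\ge2$. Put $\theta=2/\log k$,
and let the probability vector $p$ maximize
$$
\Psi(p):=\Bigl\|\sum_ip_iv_i\Bigr\|^2+\theta H(p),
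\qquad\text{where}\quad H(p):=-\sum_ip_i\log p_i .
$$
Comparison with the uniform vector gives $H(p)\ge\log k-1/\theta=\frac12\log k$.
Since $H(p)\le\log2+(1-\max_ip_i)\log k$, we get $\max_ip_i\le\frac34$.

Let $g\in\rr^k$ satisfy $\sum p_ig_i=0$. The second derivative of $\Psi$ along
the path $\bigl(p_i(1+tg_i)\bigr)_i$ is nonpositive at $t=0$. Thus
$$
\Bigl\|\sum_ip_ig_iv_i\Bigr\|^2\le\frac\theta2\sum_ip_ig_i^2 .
$$
Let $I,I'$ be independent indices with law $p$, and let $\|u\|\le1$. For
$g_i=\im\langle v_i,u\rangle-\Eb\im\langle v_I,u\rangle$ we have
$\sum p_ig_i^2=\im\langle\sum p_ig_iv_i,u\rangle$. The last display then gives
$\Var\im\langle v_I,u\rangle\le\theta/2$.

The variable $Z=\im\langle v_I,v_{I'}\rangle$ has mean zero by antisymmetry.
Applying the variance bound with $u=v_{I'}$ and with $u=\Eb v_I$, we obtain
$$
\Eb Z^2=\Eb\Var(Z\mid I')+\Var\Eb[Z\mid I']\le\theta .
$$
On the other hand, $\Eb Z^2\ge\gamma^2\,\Pb[I\ne I']\ge\gamma^2/4$.
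\end{proof}

\subsection{A construction}
The next lemma is a form of the usual fingerprinting argument for the
``greater than'' relation.

\begin{lemma}\label{l:code}
Let $m=3d^4$. There are vectors $\alpha_u,\beta_u\in\{\pm1\}^m$, indexed by
$u\in\{\pm1\}^d$, such that the integer
$$
\sigma(u,v):=\langle\alpha_u,\beta_v\rangle-\langle\alpha_v,\beta_u\rangle
$$
is nonzero whenever $u\ne v$.
\end{lemma}

\begin{proof}
Put $b=3d^3$. To each $\pm1$ word of length less than $d$, assign an independent
uniform vector $c(\cdot)\in\{\pm1\}^b$. By Hoeffding's inequality, two of these
vectors have inner product at least $b/d$ in absolute value with probability at
most $2e^{-3d/2}$. There are fewer than $4^d/2$ pairs. So we can fix an assignment
in which all these inner products are less than $b/d$ in absolute value.

Write $u_{<i}=(u_1,\dots,u_{i-1})$. Let $\beta_u$ be the concatenation of the
vectors $c(u_{<i})$ over $i\in[d]$, and let $\alpha_u$ be the concatenation of
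the vectors $u_i\,c(u_{<i})$. Then
$$
\sigma(u,v)=\sum_{i=1}^d(u_i-v_i)\,\langle c(u_{<i}),c(v_{<i})\rangle .
$$
The first index where $u$ and $v$ differ contributes $\pm2b$. Earlier indices
contribute zero, and later ones contribute less than $2b$ in total absolute value.
\end{proof}

The $2^d$ unit vectors $(\alpha_u+\sqrt{-1}\,\beta_u)/\sqrt{2m}$ satisfy the
hypothesis of Lemma~\ref{l:hilbert} with $\gamma=1/(2m)$. So that lemma is sharp
up to the exponent of $\gamma$.

\section{Proof outline}\label{s:outline}

\subsection{Definition of marked diamonds}
Until the end of Section~\ref{s:lower}, put
$$
m:=3d^4,\qquad K:=512\,m,\qquad N:=128\,m+1,\qquad M:=2N .
$$
Let $A\subset[K]$ have $N$ elements. The \emph{diamond} $Q_A$ has a least element
$x$, a greatest element $z$, and $M$ pairwise incomparable \emph{middle}
elements. These are the \emph{unprimed} elements $y_a$ and the \emph{primed}
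elements $y'_a$, where $a\in A$. We refer to the symbols $x,z,y_a,y_a'$ as
\emph{labels}. Note that
$$
V:=\vol\cO(Q_A)=\frac1{(M+1)(M+2)}\ \ge\ \frac2{K^2}\,.
$$

A vector $s\in\rr_{\ge0}^{2K}$ determines the \emph{marks}
$t_a:=s_1+\dots+s_a$ and $t'_a:=s_{K+1}+\dots+s_{K+a}$, for $a\in[K]$. Define
$$
\cO_A(s):=\bigl\{T\in\cO(Q_A)\,:\,T(y_a)\ge t_a\ \text{ and }\
T(y_a')\le1-t'_a\ \text{ for all }a\in A\bigr\},
$$
and let $V_A(s)$ be its volume. This is a marked order polytope in the sense
of~\cite{ABS}.

\subsection{The bias of two diamonds}
For distinct elements $p,q$ of $Q_A+Q_B$, define
\begin{equation}\label{eq:J}
J(s)=J_{A,B,p,q}(s):=\int_{\cO_A(s)\times\cO_B(s)}\sgn\bigl(T(p)-T(q)\bigr)\,dT .
\end{equation}
The elements $p,q$ may lie in the same diamond. Let $s(h,h')$ be the vector whose
first $K$ coordinates equal $h$ and whose last $K$ coordinates equal $h'$. Its
marks are $t_a=ah$ and $t_a'=ah'$. We abbreviate $J(s(h,h'))$ to $J(h,h')$.

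The substitution $T\to1-T$, together with the exchanges $x\leftrightarrow z$,
$y_a\leftrightarrow y_a'$ and $h\leftrightarrow h'$, changes the sign of $J$.
We call this symmetry \emph{duality}.

\begin{lemma}[Main Lemma]\label{l:main}
There are a family $\cA$ of at least $2^d/\poly$ subsets of $[K]$, each of size
$N$ and containing $K$, and real numbers $h,h'\in[1/\poly,\,K^{-5}]$, such that
$$
|J_{A,B,p,q}(h,h')|\ \ge\ 1/\poly
$$
for all distinct $A,B\in\cA$ and all distinct $p,q\in Q_A+Q_B$.
\end{lemma}

\subsection{Roadmap for the rest of the paper}
In Section~\ref{s:marks} we turn the vectors of Lemma~\ref{l:code} into subsets
of $[K]$. In Section~\ref{s:diamonds} we show that $J(h,h')$ is a polynomial with
a coefficient of size at least $1/\poly$ in degree at most six. There are
exponentially many of these polynomials, but only polynomially many truncations
to degree six. Thus one choice of $(h,h')$ works for all of them.

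In Section~\ref{s:lower} the marks become elements of two chains. We choose the
lengths of the chains so that these elements stay exponentially close to their
prescribed positions. Section~\ref{s:upper} is independent of the construction.

\section{Choosing the marks}\label{s:marks}

For $k\in\{2,3\}$ and finitely supported functions $f,g$ on $\zz$, define the
antisymmetric bilinear form
$$
\omega_k(f,g):=\sum_{a,b}f(a)\,g(b)\,\sgn(a-b)\,(a-b)^{2k}.
$$
We identify sets with their indicator functions. The construction below uses the
Prouhet--Thue--Morse signs; see e.g.~\cite{AS}.

\begin{lemma}\label{l:marks}
There are distinct sets $A_u\subset[K]$, indexed by $u\in\{\pm1\}^d$, such that:
\begin{enumerate}
\item[(i)] $|A_u|=N$ and $K\in A_u$;
\item[(ii)] $\sum_{a\in A_u}a^2$ does not depend on $u$;
\item[(iii)] for $k\in\{2,3\}$ there is a function $\zeta_k$ with
$\omega_k(A_u,A_v)=\zeta_k(u)-\zeta_k(v)-\frac12\sigma(u,v)$.
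\end{enumerate}
\end{lemma}

\begin{proof}
Define $\tau$ by $\sum_a\tau(a)\xi^a=\prod_{j=1}^7(1-\xi^{2^j})$. It takes values
$\pm1$ on $\{0,2,\dots,254\}$ and vanishes elsewhere, with $\tau(0)=1$ and
$\tau(254)=-1$. The product has a zero of order seven at $\xi=1$. Hence every
translate of $\tau$ is orthogonal to all polynomials of degree at most six.

For $i\in[m]$, let $\tau_i$ and $\tau_i'$ be the translates of $\tau$ to the right
by $512(i-1)+1$ and by $512(i-1)+254$, respectively. These $2m$ functions have
disjoint supports in $[K-1]$. Let $g$ be the function equal to $\frac12$ on these
supports, to $1$ at $K$, and to $0$ elsewhere. Then
$$
A_u:=g+\frac12\sum_{i=1}^m\bigl(\alpha_u(i)\,\tau_i+\beta_u(i)\,\tau_i'\bigr)
$$
is the indicator of a set, which satisfies (i) and (ii) by orthogonality. The set
determines $(\alpha_u,\beta_u)$, so the sets are distinct by Lemma~\ref{l:code}.

If the support of one of our $2m$ functions lies entirely to the left of the
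support of another, then $\omega_k$ vanishes on the pair, because $\sgn(a-b)$ is
constant. The only other pairs of distinct functions are $\{\tau_i,\tau_i'\}$.
For these, $a<b$ holds with one exception: $a$ is the last point of the support of
$\tau_i$, and $b=a-1$ is the first point of the support of $\tau'_i$. Therefore
$\omega_k(\tau_i,\tau_i')=2\,\tau(254)\,\tau(0)=-2$. Now (iii) follows by
bilinearity, with $\zeta_k(u)=\omega_k(A_u,g)$.
\end{proof}

\section{Asymptotics for marked diamonds}\label{s:diamonds}

In this section, $A$ and $B$ are among the sets $A_u$, and $\ell:=2M+4$ is the
size of $Q_A+Q_B$.

\subsection{Expanding the integral}
Suppose $K(h+h')<1$. Split the integral~\eqref{eq:J} according to the ideal $S$ of
elements with coordinate in $[0,Kh]$, and the filter $S'$ of elements with
coordinate in $[1-Kh',1]$. After rescaling, each piece is a product of three
polytopes. The first is
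$$
R_S:=\bigl\{\xi:S\to[0,K]\ \text{ order preserving, with }\ \xi(y_a)\ge a\
\text{ for all unprimed }y_a\in S\bigr\}.
$$
The second is the order polytope of the poset obtained by deleting $S\cup S'$.
The third is the dual analogue of $R_S$, defined by $S'$. Let $j(S,S')$ be the
integral of the sign over this product. Then
\begin{equation}\label{eq:expand}
J(h,h')=\sum_{S,S'}h^{|S|}\,(h')^{|S'|}\,(1-Kh-Kh')^{\ell-|S|-|S'|}\;j(S,S').
\end{equation}
So $J(h,h')$ is a polynomial. Write it as $\sum c_{i,i'}\,h^i(h')^{i'}$, and let
$J^\circ$ be the sum of its terms of total degree at most six.

\begin{lemma}\label{l:few}
We have $\sum_{i+i'=k}|c_{i,i'}|\le(4K\ell)^k$ for all $k$. As $A,B,p,q$ vary, at
most $\poly$ different polynomials $J^\circ$ occur.
\end{lemma}

\begin{proof}
Since $|j(S,S')|\le K^{|S|+|S'|}$, the coefficients of~\eqref{eq:expand} are
bounded in absolute value by those of $(1+2Kh+2Kh')^\ell$. This gives the first claim.

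Only terms with $|S|+|S'|\le6$ contribute to $J^\circ$, and there are at most
$\poly$ of them. In each term, the sign is constant or depends on just one of the
three factors. The hyperplanes $\xi(r)\in\zz$ and $\xi(r)-\xi(r')\in\zz$ cut $R_S$
into simplices of volume $1/|S|!$. On each simplex the order of the coordinates is
fixed. The same holds for the third factor. Hence
$$
j(S,S')=\frac{b\,\nu}{(6!)^2}\,,\qquad\text{where}\quad b\in\zz,\quad|b|\le\poly,
$$
and $\nu$ is either the volume of the second factor or the integral of the sign
over it.

The number $\nu$ depends only on the isomorphism type of the remaining poset, with
$p$ and $q$ distinguished if they belong to it. For given $d$ there are $O(1)$
such types, since at most six elements were deleted from two diamonds of fixed
size. Thus each of the $28$ coefficients of $J^\circ$ is a linear combination of
$O(1)$ fixed real numbers, with integer weights bounded by $\poly$. This gives the
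second claim.
\end{proof}

\subsection{Elements with different labels}

\begin{lemma}\label{l:different}
If $p$ and $q$ have different labels, then
$\max\{|c_{0,0}|,|c_{2,0}|,|c_{0,2}|\}\ge1/\poly$.
\end{lemma}

\begin{proof}
First suppose that $p,q$ are not both middle elements. The number $c_{0,0}/V^2$ is
the mean of the sign on $\cO(Q_A+Q_B)$. If $p,q$ lie in the same diamond, they are
comparable, and this mean is $\pm1$. Otherwise their coordinates are independent.
We have $\Eb\,T(x)=1/(M+3)$, and a middle coordinate has density at most $(M+2)/M$.
So a given middle or top element of one diamond precedes the bottom element of the
other with probability at most $1/M$. Together with the dual bound, this gives
$|c_{0,0}|\ge(1-2/M)V^2$.

Now let $p,q$ be middle elements. For a middle element $r$, put $a(r)=a$ if $r$
has label $y_a$, and $a(r)=0$ if $r$ is primed. By duality we may assume that
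$a(p)\ne a(q)$.

To compute $c_{2,0}$, set $h'=0$ and let $h\to0$ with $d$ fixed. The domain of
integration is $\cO(Q_A+Q_B)$ with the sets $\{T(r)<a(r)h\}$ removed. Any two of
these sets intersect in volume $O(h^3)$. On the set belonging to $r$, the
coordinates of $r$ and of the element below it range over a triangle of area
$a(r)^2h^2/2$. Up to volume $O(h)$, the other coordinates range over the order
polytope of the poset with these two elements deleted. That polytope has volume
$V/M$. Therefore
$$
c_{2,0}=-\frac{V}{2M}\sum_ra(r)^2\,\gamma_r ,
$$
where $\gamma_p=-1$ and $\gamma_q=1$, and for other $r$ the number $\gamma_r$ is
the mean of the sign on that smaller polytope.

If $p,q$ lie in the same diamond, then $\gamma_r=0$ for $r\ne p,q$ by symmetry. In
this case put $\gamma=0$. If they lie in different diamonds, then $\gamma_r$ has a
common value $\gamma$ for all $r\ne p$ in the diamond of $p$, and the value
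$-\gamma$ for all $r\neq q$ in the diamond of $q$. By Lemma~\ref{l:marks}(ii), in
both cases
$$
c_{2,0}=\frac V{2M}\,(1+\gamma)\,\bigl(a(p)^2-a(q)^2\bigr).
$$
It remains to bound $1+\gamma$ in the second case. On the smaller polytope, $T(p)$
has density at most $M/(M-1)$, while $T(q)$ is independent of it and symmetric
about $\frac12$. Hence
$1+\gamma=2\,\Pb[T(p)>T(q)]\ge\Pb[T(p)>\frac12]\ge\frac13$.
\end{proof}

\subsection{Elements with the same label}
This is where the code is used. For any $u,v\in\{\pm1\}^d$, consider the poset
$Q_{A_u}+Q_{A_v}$, with $p$ in the first diamond and $q$ in the second. Define
\begin{align*}
\Gamma_2(u,v)&:=c_{4,0},\quad\text{where $p,q$ are the two bottom elements,}\\
\Gamma_3(u,v)&:=c_{6,0},\quad\text{where $p,q$ are primed middle elements.}
\end{align*}
When $h'=0$, the primed elements of a diamond are interchangeable. So $\Gamma_3$
does not depend on which of them are chosen. Both matrices are antisymmetric.

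\begin{lemma}\label{l:rank}
For $k\in\{2,3\}$, we have $\Gamma_k=\kappa_k\,\sigma+E_k$, where the matrix $E_k$
has rank $O(1)$, and
$$
\kappa_k:=\frac{(-1)^{k+1}}{2\,(2k)!\,(M+2-k)^2}\,.
$$
\end{lemma}

\begin{proof}
The terms of~\eqref{eq:expand} which contribute to $c_{2k,0}$ have
$S'=\varnothing$ and $|S|\le2k$. Such an ideal contains no top element. Define the
\emph{pattern} of $S$ to be the following data: which of $p$, $q$ and the two
bottom elements it contains, and how many other primed and unprimed elements it
has in each diamond. There are $O(1)$ patterns. The pattern determines $|S|$ and
the number $\nu$ from the proof of Lemma~\ref{l:few}. We consider the total
contribution of each pattern as a matrix indexed by $(u,v)$.

If $S$ does not contain both $p$ and $q$, then the sign does not depend on the
point of $R_S$. Since $R_S$ is a product over the two diamonds, the contribution
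has the form $\varphi(u)\psi(v)$. If $S$ has no unprimed element in one of the
diamonds, then the contribution depends on only one of $u,v$. In both cases it has
rank at most one.

Otherwise $S$ contains $p$, $q$, both bottom elements, and an unprimed element of
each diamond, say $y_a$ in the first and $y_b$ in the second. These are already
$2k$ elements, so there are no others. What remains of each diamond is its top
element above $M+1-k$ middle elements. Hence $\nu=(M+2-k)^{-2}$.

In the factor of $R_S$ coming from the first diamond, let $F_a(t)$ be the volume of
the part where $\xi(p)\le t$. For $k=2$ this is
$\int_0^t(K-\max\{\xi,a\})\,d\xi$, and for $k=3$ there is one further integration.
Thus
$$
F_a(t)=(K-a)\frac{t^{k-1}}{(k-1)!}-\frac{(t-a)_+^k}{k!}\,,
$$
and the contribution of this pattern is
\begin{equation}\label{eq:pattern}
\frac1{(M+2-k)^2}\sum_{a\in A_u}\sum_{b\in A_v}\ \int_0^K
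\bigl(F_a'F_b-F_aF_b'\bigr)\,dt .
\end{equation}

Expand the integral. The terms with at most one truncated power are polynomials
in $a,b$ of bounded degree. The terms with two truncated powers add up to
$$
\frac{k\,(a-b)}{(k!)^2}\int_{\max\{a,b\}}^K\bigl((t-a)(t-b)\bigr)^{k-1}dt .
$$
This too would be a polynomial if the lower limit were $(a+b)/2$. By the beta
integral,
$$
\int_{(a+b)/2}^{\max\{a,b\}}\bigl((t-a)(t-b)\bigr)^{k-1}dt
=\frac{(-1)^{k-1}}2\,\frac{((k-1)!)^2}{(2k-1)!}\,|a-b|^{2k-1}.
$$
Consequently,
$$
\int_0^K\bigl(F_a'F_b-F_aF_b'\bigr)\,dt
=\frac{(-1)^k}{(2k)!}\,\sgn(a-b)\,(a-b)^{2k}+\Pi_k(a,b),
$$
where $\Pi_k$ is a polynomial of degree $O(1)$ that does not depend on $u,v$. Each
monomial of $\Pi_k$ contributes a matrix of rank at most one
to~\eqref{eq:pattern}. The first term contributes
$-2\kappa_k\,\omega_k(A_u,A_v)$. By Lemma~\ref{l:marks}(iii), this differs from
$\kappa_k\,\sigma(u,v)$ by a matrix of rank at most two.
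\end{proof}

\begin{lemma}\label{l:same}
There is a set $U\subset\{\pm1\}^d$ with $|U|\ge2^d/\poly$, such that
$|\Gamma_k(u,v)|\ge1/\poly$ for $k\in\{2,3\}$ and all distinct $u,v\in U$.
\end{lemma}

\begin{proof}
The matrices $E_k$ are antisymmetric. Their entries are bounded by $\poly$, by
Lemma~\ref{l:few} and the bound $|\sigma|\le2m$. So the vectors
$\bigl(E_2(u,\cdot),E_3(u,\cdot)\bigr)$ lie in a subspace of dimension $O(1)$, and
have supremum norm at most $\poly$. By the usual volume bound, they can be divided
into at most $\poly$ classes, each of diameter at most
$\frac12\min\{|\kappa_2|,|\kappa_3|\}$ in this norm. Let $U$ be the index set of a
largest class. For distinct $u,v\in U$,
$$
|E_k(u,v)|=|E_k(u,v)-E_k(v,v)|\le\tfrac12|\kappa_k| .
$$
Since $|\sigma(u,v)|\ge1$, we get $|\Gamma_k(u,v)|\ge\frac12|\kappa_k|$.
\end{proof}

\subsection{Proof of Main Lemma~\ref{l:main}}
Take $\cA=\{A_u:u\in U\}$. Let $A,B\in\cA$ be distinct, and let $p\ne q$. Then
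$J^\circ$ has a coefficient of absolute value at least $1/\poly$. Indeed, for
different labels this is Lemma~\ref{l:different}. For a common label $x$ or $y_a'$
it is Lemma~\ref{l:same}, and for a common label $z$ or $y_a$ it follows by duality.

By Lemma~\ref{l:few}, there is therefore a number $D\le\poly$ such that at most
$D$ polynomials $J^\circ$ occur for this family, each having a coefficient of
absolute value at least $1/D$. Put
$$
D':=D\,(2C_0D)^6,\qquad \ep:=\frac1{4D'\,(8K\ell)^7}\,.
$$
Apply Theorem~\ref{t:CW} to the polynomials $D\ep^{-6}J^\circ(\ep\xi,\ep\xi')$,
with $\theta=(2C_0D)^{-6}$. The exceptional sets have total area at most
$\frac12$. Hence there are $h,h'\in[\ep,2\ep]$ such that
$|J^\circ(h,h')|\ge\ep^6/D'$ for all these polynomials at once. By
Lemma~\ref{l:few},
$$
|J(h,h')-J^\circ(h,h')|\le\sum_{k\ge7}(8K\ell\ep)^k\le2\,(8K\ell\ep)^7
=\frac{\ep^6}{2D'}\,.
$$
Thus $|J(h,h')|\ge\ep^6/(2D')\ge1/\poly$. Finally,
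$1/\poly\le\ep\le\frac12K^{-5}$. \qed

\section{The lower bound}\label{s:lower}

Fix $\cA,h,h'$ as in the Main Lemma. Put $W:=|\cA|$ and $s^*:=s(h,h')$. Note that
$W$ exceeds every fixed power of $d$, once $d$ is large.

\subsection{Construction of the poset}
Each $V_A$ is log-concave by Pr\'ekopa's theorem. Near $s^*$ it is a polynomial,
as one sees by cutting $[0,1]$ at the points $t_a$ and $1-t'_a$, and summing over
the ways to distribute the elements among the resulting intervals. Moving one mark
by $\theta$ changes $\cO_A(s)$ by a set of volume at most $\theta$. In particular,
\begin{equation}\label{eq:vol}
K^{-2}\le V-2MK^{-4}\le V_A(s)\le1\qquad\text{if all }s_i\le2K^{-5}.
\end{equation}
For $i\in[2K]$, define
$$
\pi_i:=-\sum_{A\in\cA}\frac{\partial\log V_A}{\partial s_i}(s^*),
\qquad n_i:=\lceil\pi_i\,s_i^*\rceil .
$$

\begin{lemma}\label{l:pressure}
We have $W/\poly\le\pi_i\le WK^3$ for all $i$.
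\end{lemma}

\begin{proof}
By duality, assume $i\le K$. The number $-\partial V_A/\partial s_i$ is the sum of
the volumes of the sections $\{T(y_a)=t_a\}$ of $\cO_A(s^*)$, over $a\in A$ with
$a\ge i$. This sum is at most $K$. Since $K\in A$, it includes the section for
$a=K$. That section contains the box in which $T(x)\in[0,Kh]$ and
$T(z)\in[1-\frac1M,1]$, and the other $M-1$ middle coordinates lie in
$[\frac1M,1-\frac1M]$. The volume of the box is at least $1/\poly$. Now
use~\eqref{eq:vol}.
\end{proof}

Let $\mathcal C$ be a chain divided, from bottom to top, into blocks of sizes
$n_1+1,\dots,n_K+1$. Let $c_a$ be the greatest element of the $a$-th block.
Dually, let $\mathcal C'$ be a chain divided, from top to bottom, into blocks of
sizes $n_{K+1}+1,\dots,n_{2K}+1$. Let $c_a'$ be the least element of its $a$-th block.

Let $Q$ be the disjoint union of the diamonds $Q_A$ over $A\in\cA$. \emph{The
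poset $P$ is obtained from $\mathcal C+Q+\mathcal C'$ by adding the relations}
$$
c_a\prec y_a\quad\text{and}\quad y_a'\prec c_a'
\qquad\text{\emph{in every diamond $Q_A$, for all $a\in A$},}
$$
\emph{and taking the transitive closure.} All these relations hold in
$\mathcal C\oplus Q\oplus\mathcal C'$, so $P$ is a poset.

\subsection{Concentration of the marks}
Let $T$ be uniform in $\cO(P)$. Define the random vector $s$ by $t_a=T(c_a)$ and
$t_a'=1-T(c_a')$. Given $s$, the diamonds are independent and uniform in the
polytopes $\cO_A(s)$. Integrating out the diamonds and the remaining chain
elements shows that $s$ has density proportional to
$$
f(s):=\prod_{i=1}^{2K}s_i^{\,n_i}\ \prod_{A\in\cA}V_A(s),
\qquad s\in\rr_{>0}^{2K}.
$$
The constraints $t_K,t_K'\le1$ hold automatically on the support of $f$, because
every $A$ contains $K$. Call $s$ \emph{good} if $|s_i/s_i^*-1|\le W^{-1/4}$ for
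all $i$.

\begin{lemma}\label{l:good}
The vector $s$ is good with probability at least $1-1/W$.
\end{lemma}

\begin{proof}
The function $\Phi(s):=\log f(s^*)-\log f(s)$, extended by $+\infty$ outside the
support, is convex and vanishes at $s^*$. So $\Phi(\frac{s+s^*}2)\le\frac12\Phi(s)$,
and a change of variables gives $\int e^{-\Phi/2}\le4^K\int e^{-\Phi}$. In other words,
\begin{equation}\label{eq:moment}
\Eb\,e^{\Phi(s)/2}\le4^K .
\end{equation}
Put $r_i=s_i/s_i^*$. On the support of $f$ we have $r_i\le\poly$. The concave
function $\sum_A\log V_A$ lies below its tangent plane at $s^*$, and
$|n_i-\pi_is_i^*|\le1$. Hence
$$
\Phi(s)\ \ge\ \sum_i\bigl(\pi_is_i^*(r_i-1)-n_i\log r_i\bigr)
\ \ge\ \sum_in_i\,(r_i-1-\log r_i)-\poly .
$$
The summands on the right are nonnegative, and $n_i\ge W/\poly$ by
Lemma~\ref{l:pressure}. If $s$ is not good, then
$r_i-1-\log r_i\ge\frac14W^{-1/2}$ for some $i$, and so $\Phi(s)\ge2W^{1/3}$.
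By~\eqref{eq:moment} and Markov's inequality, this has probability at most
$4^Ke^{-W^{1/3}}\le1/W$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:lower}}
We first show that $\de(P;p,q)\ge1/\poly$ for all $p\ne q$.

Suppose that $p,q\in Q$. Choose distinct $A,B\in\cA$ with $p,q\in Q_A+Q_B$. Then
$$
\Eb\bigl[\sgn(T(p)-T(q))\mid s\bigr]=\frac{J(s)}{V_A(s)\,V_B(s)}\,.
$$
For good $s$, every mark is within $W^{-1/4}$ of its value at $s^*$. Thus
$$
|J(s)-J(s^*)|\le2M\,W^{-1/4}\le\tfrac12|J(s^*)|,
$$
by the Main Lemma. So for good $s$ the conditional expectation has the sign of
$J(s^*)$, and absolute value at least $\frac12|J(s^*)|$. By Lemma~\ref{l:good},
$$
\de(P;p,q)\ge\tfrac12|J(s^*)|-2/W\ge1/\poly .
$$

Suppose that $p\in\mathcal C$. For good $s$ we have $T(p)\le2K^{-4}$. If $q\in Q$,
then~\eqref{eq:vol} gives $\Pb[T(q)<T(p)]\le2K^{-2}+1/W$. If $q\in\mathcal C'$, then
$T(p)<T(q)$ for all good $s$. If $q\in\mathcal C$, then $p$ and $q$ are comparable.
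In all three cases $\de(P;p,q)\ge\frac12$. The case $p\in\mathcal C'$ is dual.

No element of $Q$ lies below an element of $\mathcal C$ or above an element of
$\mathcal C'$. So $P$ induces the original order on $Q$, and the $WM$ middle
elements form an antichain. We have shown that, for an absolute constant $C$ and
every large $d$,
\begin{equation}\label{eq:result}
\de(P)\ge d^{-C}\qquad\text{and}\qquad\operatorname{width}(P)\ge WM\ge2^{d/2}.
\end{equation}
In particular $d=O(\log n)$, which gives the required bound on $\de(P)$. By
Lemma~\ref{l:pressure}, the two chains have at most $2K(WK^{-2}+2)\le W$ elements
in total. Hence $n\le W(M+3)$, and the width is $(1-o(1))\,n$.

It remains to bound the dimension. The poset $\mathcal C\oplus Q\oplus\mathcal C'$
is series-parallel, so it is the intersection of two linear orders. By a standard
lemma of Hiraguchi (see~\cite[Ch.~1]{Tro}), for any chain in a poset there is a
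linear extension in which each element of the chain follows all elements
incomparable with it. Take such an extension of $P$ for $\mathcal C$, and one with
the dual property for $\mathcal C'$. Every incomparable pair of $P$ appears in both
orders among these four linear extensions. \qed

\section{The upper bound}\label{s:upper}

\subsection{Setup}
Let $P=(X,\prec)$ have an antichain of size $w\ge3$. We may assume that $P$ has a
least element $\hat0$ and a greatest element $\hat1$, since adjoining them does
not change $\de(P)$. Let $\xi_2,\dots,\xi_n$ be exponential variables of mean one,
independent of each other and of $L$. Put
$$
Y_u:=\xi_2+\dots+\xi_{L(u)}\qquad(u\in X).
$$
The vector $Y$ has the same order as $L$. It has the log-concave density
$\exp(-Y_{\hat1})/e(P)$ on the cone of order preserving vectors with
$Y_{\hat0}=0$. Hence~\eqref{eq:lc} applies to every nonzero linear function of
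$Y$. Define a metric on $X$ by
$$
\rho(u,v):=\Eb|L(u)-L(v)|=\Eb|Y_u-Y_v| .
$$

\begin{lemma}\label{l:basic}
\begin{enumerate}
\item[(i)] Every $\rho$-ball of radius $R$ has at most $4R+1$ elements.
\item[(ii)] There is an element $x\ne\hat0,\hat1$ with $\rho(x,u)\ge w/4$ for all $u\ne x$.
\item[(iii)] Let $I$ be an ideal with $\hat0\in I$ and $\hat1\notin I$. Then
$$
G:=\min\{Y_v-Y_u\,:\,u\in I,\ v\notin I,\ u\prec v\}
$$
is exponential with mean one.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Suppose the ball has center $u_0$ and $k$ other elements $u$. The numbers
$L(u)-L(u_0)$ are distinct nonzero integers, so their absolute values add up to at
least $k^2/4$. Taking expectations gives $k^2/4\le kR$.

(ii) By Theorem~\ref{t:EHS}, some element $x$ of the antichain has
$e(P-x)\le e(P)/w$. Given the other coordinates, $Y_x$ is uniform on an interval,
of length $\Lambda$ say. Integrating out $Y_x$ gives
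$\Eb[1/\Lambda]=e(P-x)/e(P)$. So $Y_x-Y_u$ has density at most $1/w$, which implies
$\Eb|Y_x-Y_u|\ge w/4$.

(iii) Adding $t\ge0$ to all coordinates outside $I$ maps the cone bijectively onto
its subset $\{G\ge t\}$, and multiplies the density by $e^{-t}$.
\end{proof}

\subsection{A packing bound}
The next lemma is a quantitative counterpart of the doubling lemma
in~\cite[\S3]{Air}.

\begin{lemma}\label{l:packing}
Suppose $\de(P)\ge\ep>0$. Let $0<r\le R$, and let $S\subset X$ satisfy
$r\le\rho(u,v)\le R$ for all distinct $u,v\in S$. Then
$$
\log|S|\le\frac{32\,H^2}{\ep^2}\,,\qquad\text{where}\quad
H:=\log\frac{1296\,R}{\ep^3\,r}\,.
$$
\end{lemma}

\begin{proof}
Put $t_0=\ep/(6R)$ and $t_1=216/(\ep^2r)$, so that $H=\log(t_1/t_0)$. By the
Dirichlet integral, the function
$$
g(z):=\frac2\pi\int_{t_0}^{t_1}\frac{\sin tz}t\,dt
\qquad\text{satisfies}\qquad
|\sgn z-g(z)|\le t_0|z|+\min\Bigl\{1,\frac2{t_1|z|}\Bigr\}.
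$$
Let $Z=Y_u-Y_v$ for distinct $u,v\in S$. By~\eqref{eq:lc}, we have
$|Z|\le\ep r/18$ with probability at most $\ep/6$. Outside this event, the minimum
above is at most $\ep/6$. Also $t_0\,\Eb|Z|\le\ep/6$. Hence
$\Eb|\sgn Z-g(Z)|\le\ep/2$, and so $|\Eb\,g(Z)|\ge\ep/2$.

Choose $t\in[t_0,t_1]$ with density $1/(Ht)$, independently of $Y$. The random
variables $\phi_u:=\exp(\sqrt{-1}\,tY_u)$ are unit vectors in $L^2$, and
$$
|\im\langle\phi_u,\phi_v\rangle|=\frac{\pi}{2H}\,|\Eb\,g(Z)|\ge\frac{\ep}{2H}\,.
$$
Now apply Lemma~\ref{l:hilbert}.
\end{proof}

\subsection{Proof of Theorem~\ref{t:upper}}
We may assume that $w$ is large. Suppose for contradiction that
$$
\de(P)\ \ge\ \ep:=120\,\frac{\log\log w}{\sqrt{\log w}}\,.
$$
Take $x$ as in Lemma~\ref{l:basic}(ii). The set
$I:=\{u:\Pb[Y_u\le Y_x]>\frac12\}$ is an ideal which contains $\hat0$ and $x$, but
not $\hat1$. Call $(u,v)$ a \emph{cut pair} if $u\in I$, $v\notin I$ and
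$u\prec v$. We show that with high probability $Y_v-Y_u\ge1$ for every cut pair.
This will contradict Lemma~\ref{l:basic}(iii).

\smallskip\noindent\emph{Step 1: cut pairs are far apart.}
For a cut pair, put $\Delta(u,v):=\max\{\rho(x,u),\rho(x,v)\}$. Since $v\ne x$, we
have $\Delta(u,v)\ge w/4$. We claim that
\begin{equation}\label{eq:long}
\rho(u,v)\ge\ep^2\Delta(u,v)/12 .
\end{equation}
This is clear if $u=x$. Otherwise,
$$
\Pb[Y_u<Y_x<Y_v]=\Pb[Y_u<Y_x]-\Pb[Y_v<Y_x]\ge\frac{1+\ep}2-\frac{1-\ep}2=\ep .
$$
Let $y\in\{u,v\}$ attain the maximum $\Delta=\Delta(u,v)$. By~\eqref{eq:lc}, we have
$|Y_x-Y_y|\le\ep\Delta/6$ with probability at most $\ep/2$. Hence
$Y_v-Y_u\ge\ep\Delta/6$ with probability at least $\ep/2$. This
proves~\eqref{eq:long}.

\smallskip\noindent\emph{Step 2: cut pairs fall into few groups.}
Fix $R=2^jw/2$ for an integer $j\ge0$. Consider the cut pairs with
$R/2\le\Delta(u,v)<R$, and put
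$$
\theta:=\frac{\ep^2R}{600}\ge1,\qquad r:=\frac{\theta}{108\log R}\,.
$$
Let $S$ be a maximal $r$-separated subset of the ball of radius $R$ around $x$.
Apply Lemma~\ref{l:packing}, with $2R$ in place of $R$. Since $1/\ep\le\log R$, we
have $H\le7\log\log R$. Since $R\ge w/2$, we also have
$(\log\log R)^2/\log R\le2(\log\log w)^2/\log w$. Therefore
$$
\log|S|\le\frac{32\cdot49\cdot2}{120^2}\,\log R\le\frac14\log R .
$$
Assign each element of the ball to a point of $S$ within distance $r$. Group the
cut pairs $(u,v)$ according to the points assigned to $u$ and to $v$. There are at
most $\sqrt R$ groups.

\smallskip\noindent\emph{Step 3: a group rarely has a small gap.}
Fix a nonempty group, and let $G'$ be the minimum of the differences $Z=Y_v-Y_u$
over its pairs. Let $Z_0$ be one of these differences. By~\eqref{eq:long} we have
$\Eb Z_0\ge\ep^2R/24$. So~\eqref{eq:lc} gives $\Pb[Z_0\le2\theta]\le\frac14$.

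Every other difference $Z$ in the group has $\Eb|Z-Z_0|\le4r$. By~\eqref{eq:lc},
$$
\Pb\bigl[|Z-Z_0|>\theta\bigr]\le2e^{-\theta/(36r)}=2R^{-3}.
$$
The group has at most $(4R+1)^2$ pairs, by Lemma~\ref{l:basic}(i). It follows that
$\Pb[G'\ge\theta]\ge\frac12$.

The variable $G'$ is a concave function of $Y$. By Pr\'ekopa's theorem, the function
$t\mapsto\Pb[G'\ge t]$ is log-concave. It equals $1$ at $t=0$, so
$\Pb[G'\ge1]\ge2^{-1/\theta}\ge1-1/\theta$.

\smallskip
Summing over all groups and all $R=2^jw/2$, we obtain
$$
1-\frac1e=\Pb[G<1]\le\sum_R\sqrt R\cdot\frac{600}{\ep^2R}
=O\Bigl(\frac{\log w}{\sqrt w}\Bigr).
$$
This is false for large $w$. \qed

\subsection{Proof of Theorem~\ref{t:main}}
The upper bound is Theorem~\ref{t:upper}. For the lower bound,
apply~\eqref{eq:result} with $d=\lceil2\log_2w\rceil$. \qed

\section{Conjectures and open problems}\label{s:conj}

\subsection{The exponent}
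The constant $C$ produced by our construction is large, and we have not tried to
optimize it. We do not know the correct exponent.

\begin{prob}
Is there a constant $c$ with $\eta(w)=(\log w)^{-c+o(1)}$? If so, determine it.
\end{prob}

\subsection{Polynomial rates}
Our results do not settle the conjecture \cite[Conj.~12.2]{CPP1} that
$\de(P_\lambda)=O(n^{-1/2})$ for all Young diagrams other than chains.
Theorem~\ref{t:lower} does show that no general bound in terms of width or range
can imply it, since both parameters are $(1-o(1))\,n$ in our examples. We expect
that skew diagrams are too rigid to carry a code of the kind used here.

\begin{conj}
There are constants $C,c>0$ such that $\de(P_{\lambda/\mu})\le Cw^{-c}$ for every
skew Young diagram whose poset has width $w$.
\end{conj}

\begin{prob}
Does a bound $\de(P)\le Cw^{-c}$ hold for posets of dimension two? Does it hold
for posets of height two?
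\end{prob}

\section{Final remarks}\label{s:final}

\subsection{}
The proof of Theorem~\ref{t:upper} uses the width only in
Lemma~\ref{l:basic}(ii). The theorem therefore remains true with $w$ replaced by
the larger parameter $\max_xe(P)/e(P-x)$.

\subsection{}
The code has to be written at both ends of a diamond. An unprimed element $y_a$
never goes below its own mark $t_a$, so the singularities of its density record
only the part of the lower code beyond $a$. The unprimed elements are separated
from each other by the upper code instead, and the primed elements by the lower one.

\subsection{}
Nothing here gives new cases of the $\frac13$--$\frac23$ conjecture. For posets of
large width it was proved in~\cite{ACPP}, and it also follows from
Theorem~\ref{t:Aires}.

\end{document}
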